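\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ed}{\mathfrak d}
\newcommand{\D}{\mathcal D}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}

\title{Reflected Brownian motion in a three-dimensional cone:\\ explicit criterion for absorption at the vertex\\ and mean absorption time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
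For an obliquely reflected Brownian motion in a planar wedge, the Varadhan--Williams parameter $\alpha$ decides whether the vertex is reached, and whether it is reached in finite mean time. We answer both questions explicitly in a trihedral cone, or equivalently in the octant with any non-degenerate covariance. We assume only that the semimartingale condition holds along the edges. Each criterion is the sign of an integral expression built from a Gauss hypergeometric function, and the critical cases are included. We also compute the mean absorption time of the driftless process. Consequences are a necessary and sufficient condition for quadruple collisions of competing Brownian particles, and an explicit recurrence classification of the corresponding zero-drift random walks in $\mathbb Z_+^3$. The proofs use a Riemann--Hilbert problem on a spherical triangle and a Weierstrass-type representation.
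\end{abstract}

\section{Introduction}

\paragraph{Context}
In a planar wedge of angle $\beta$ with reflection angles $\delta$ and $\varepsilon$, the behaviour of reflected Brownian motion near the vertex can be read off the number $\alpha=(\delta+\varepsilon-\pi)/\beta$. Varadhan and Williams~\cite{VW} proved that the driftless process reaches the vertex if and only if $\alpha>0$, and does so in finite mean time if and only if $\alpha>2$. The first criterion also says, for any drift, when the absorption probability is non-zero. For $\alpha\geq1$ this probability was studied by Ernst, Franceschi and Huang~\cite{EFH}. Flin and Franceschi~\cite{FF}, whose article is our starting point, determined when it is a finite sum of exponentials.

In dimension three, no general explicit answer seems to be known even to the first question, namely whether the absorption probability vanishes. Franceschi and Raschel~\cite{FR} treat reflections so strong that the process cannot be continued as a semimartingale after reaching the vertex. Bruggeman and Sarantsev~\cite{BS} give sufficient conditions for hitting the vertex and for avoiding it, and point out the gap between them. For particle systems, this means that triple collisions have an exact criterion~\cite{IK,Sa} while quadruple collisions have only sufficient conditions~\cite{BS,IS}. This article gives the three-dimensional versions of both Varadhan--Williams criteria.

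\paragraph{Key parameters and main results}
Let $n_1,n_2,n_3$ be linearly independent unit vectors of $\R^3$, and let
\[
C:=\{x: n_i\cdot x\geq0,\ i=1,2,3\},\qquad F_i:=\{x\in C:n_i\cdot x=0\}.
\]
The face $F_i$ carries a reflection vector $r_i$ with $n_i\cdot r_i=1$. We consider a continuous process in $C$, started at $x\neq0$, such that
\begin{equation}\label{eq:Z}
Z_t=x+B_t+\mu t+\sum_{i=1}^3r_iL^i_t,\qquad t\leq T:=\inf\{t:Z_t=0\}.
\end{equation}
Here $B$ is a standard Brownian motion, and $L^i$ is adapted, continuous, non-decreasing and increases only when $Z\in F_i$. Indices are taken modulo $3$. Projecting along the $k$th edge $F_{k+1}\cap F_{k+2}$ gives a wedge of angle $\beta_k$ with reflection angles $\delta_k,\varepsilon_k\in(0,\pi)$, measured from the sides oriented away from the apex. Throughout the article we assume
\begin{equation}\label{eq:H}
\alpha_k:=\frac{\delta_k+\varepsilon_k-\pi}{\beta_k}<1,\qquad k=1,2,3.\tag{H}
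\end{equation}
This is the usual condition for the process to be a semimartingale along the edges. Nothing is assumed at the vertex.

Let $\Omega:=C\cap\mathbb S^2$, a spherical triangle with vertex $p_k$ on the $k$th edge. Let $X$ be the conformal map from the upper half-plane onto $\Omega$ which sends $z_1=0$, $z_2=1$, $z_3=\infty$ to $p_1,p_2,p_3$. It is given by a ratio of hypergeometric functions, see~\eqref{eq:schwarz}. For real $t$, let $\tau(t)=X'(t)/|X'(t)|$ and let $r(t)$ be the reflection vector at $X(t)$. We set
\begin{equation}\label{eq:G}
\theta:=\arctan(r\cdot\tau),\qquad
G(z):=\exp\left(-\frac1\pi\int_\R\Big(\frac1{t-z}-\frac t{1+t^2}\Big)\theta(t)\,\dd t\right),\qquad h:=\Re G .
\end{equation}
The function $h$ is positive, and we view it on $\Omega$ through $X$. Our first key parameter is the \emph{effective dimension}
\begin{equation}\label{eq:d}
\ed:=3+\frac{\int_{\partial\Omega}(r\cdot X)\,h}{\int_\Omega h},
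\end{equation}
where the integrals are taken with respect to arc length and area. For normal reflection $\ed=3$. Theorem~\ref{thm:hit} states that, for every drift and every starting point,
\[
\Pb_x(T<\infty)>0\quad\Longleftrightarrow\quad\ed<2 .
\]
Corollary~\ref{cor:faces} deduces, in an orthant of any dimension, which faces of codimension three are visited. This gives the exact criterion for quadruple collisions.

Let $R:=(n_i\cdot r_j)_{i,j}$ be the reflection matrix. Our second key parameter is a number $\kappa$, defined in~\eqref{eq:kappa} by integrals of $1/G$. Theorem~\ref{thm:mean} states that, without drift, $\E_xT<\infty$ if and only if
\begin{equation}\label{eq:P}
R\text{ is invertible},\quad -R^{-1}\text{ has positive entries},\quad\text{and}\quad\kappa<0,\tag{P}
\end{equation}
and it gives a formula for $\E_xT$. Theorem~\ref{thm:walk} shows that the same two parameters classify zero-drift reflected random walks in $\mathbb Z_+^3$. The driftless results are summarised below.
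\begin{center}\small
\begin{tabular}{|c|c|c|c|c|}
\hline
&$\ed>2$&$\ed=2$&$\ed<2$, \eqref{eq:P} fails&\eqref{eq:P} holds\\\hline
$Z$&$T=\infty$, $|Z_t|\to\infty$&$T=\infty$, $\liminf|Z_t|=0$&$T<\infty$, $\E T=\infty$&$\E T<\infty$\\\hline
walk&transient&null recurrent&null recurrent&positive recurrent\\\hline
\end{tabular}
\end{center}

\paragraph{Plan and strategy of proof}
In the plane, $\alpha$ is the degree of a positive homogeneous harmonic function satisfying the boundary conditions. In dimension three, finding this degree is an eigenvalue problem on $\Omega$ with no known closed solution, and we do not solve it. We use instead that the two thresholds sit at the integer degrees $0$ and $2$. At these degrees harmonic functions can be written in terms of one holomorphic function, and the oblique conditions become a scalar Riemann--Hilbert problem solved by $G$.

Section~\ref{sec:prelim} studies this problem and proves an It\^o formula for functions that are singular on the edges, which the process may visit. Section~\ref{sec:hit} treats degree $0$. Section~\ref{sec:mean} treats degree $2$, where the main difficulty is to show that the explicit solution is positive. Section~\ref{sec:walk} deals with random walks.

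\paragraph{Related literature and perspectives}
Kwon and Williams~\cite{KW} extended the Varadhan--Williams theory to cones with a smooth cross-section, with an implicitly defined parameter. The idea of deciding the hitting problem by an average over the angular motion goes back to them. Conformal formulas such as $h=\Re G$ for stationary densities in planar domains are due to Harrison, Landau and Shepp~\cite{HLS} and to Burdzy, Chen, Marshall and Ramanan~\cite{BCMR}. The representation of Section~\ref{sec:mean} is modelled on the Weierstrass formula for minimal surfaces, which is its analogue in degree $1$.

Explicit planar results are surveyed in~\cite{Fr}. Positive recurrence in the octant with a non-zero drift is a different problem, decided by fluid paths~\cite{BDH}. Zero-drift walks in the quarter plane were classified by Asymont, Fayolle, Malyshev and Menshikov~\cite{AFM,FMM}, see also~\cite{CMW}, and Section~\ref{sec:walk} follows their Lyapunov function method.

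Our method relies on the cross-section being a surface, so it gives no criterion for faces of codimension four or more. It also leaves open the value of the absorption probability in the presence of a drift.

\section{Preliminaries}\label{sec:prelim}

The letter $K$ denotes positive constants which may change from line to line.

\paragraph{From the octant to the cone}
The coordinates $x_i=n_i\cdot x$ map $Z$ to a reflected Brownian motion in $\R_+^3$ with covariance $\Sigma:=(n_i\cdot n_j)_{i,j}$ and reflection matrix $R$. Every positive-definite covariance and every reflection matrix with positive diagonal arise in this way, after rescaling the coordinates and the local times. Condition~\eqref{eq:H} means that the $2\times2$ principal submatrices of $R$ are completely-$\mathcal S$. Under this condition~\eqref{eq:Z} has a solution, see~\cite{TW} and~\cite[Proposition~2]{FR}. Theorems~\ref{thm:hit} and~\ref{thm:mean} apply to any solution. We write $(e_k)$ for the basis dual to $(n_k)$, so that $x=\sum x_ke_k$ and $p_k=e_k/|e_k|$.

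\paragraph{Study of the edges}
Let $x^\perp$ be the projection of $x$ on $p_k^\perp$. We identify this plane with $\mathbb C$ so that $C$ projects onto the wedge $\{0\leq\arg\zeta\leq\beta_k\}$ and $p_{k+1}$ projects into $\R_+$. We let $\delta_k$ be the reflection angle on $\R_+$.

Given $a\in(\max(\alpha_k,0),1]$, choose $\delta'\in(\delta_k,\pi)$ and $\varepsilon'\in(\varepsilon_k,\pi)$ with $\delta'+\varepsilon'=\pi+a\beta_k$. The Varadhan--Williams function
\begin{equation}\label{eq:va}
v_a(\zeta):=|\zeta|^a\sin(\delta'-a\arg\zeta)
\end{equation}
is harmonic and positive in the wedge minus its apex. On the two sides, its derivatives in the directions of reflection are $a|\zeta|^{a-1}\sin(\delta'-\delta_k)$ and $a|\zeta|^{a-1}\sin(\varepsilon'-\varepsilon_k)$, and both are positive. Taking $a=1$ gives a linear form $l_k(x):=v_1(x^\perp)$ which vanishes on the $k$th edge, and is positive on the rest of $C$ and on $r_{k+1},r_{k+2}$.

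We put
\[
\lambda_k:=\alpha_k+\frac\pi{\beta_k}=\frac{\delta_k+\varepsilon_k}{\beta_k}>0,
\]
and fix numbers $\gamma_k$ and $\eta>0$ such that
\[
\max(\alpha_k,0)<\gamma_k<\gamma_k+\eta<\min(1,\lambda_k).
\]
Let $\rho(x)$ be the spherical distance from $x/|x|$ to the nearest $p_k$, and let $\gamma=\gamma(x)$ be the corresponding $\gamma_k$.

\paragraph{Uniformization}
The stereographic coordinate centred at $p_k$ is $\zeta_k(x):=x^\perp/(|x|+x\cdot p_k)$. The function $\zeta=\zeta_1\circ X$ is Schwarz's triangle map~\cite{Ne}:
\begin{equation}\label{eq:schwarz}
\zeta(z)=\mathrm{const}\cdot z^{\beta_1/\pi}\,
\frac{{}_2F_1\big(a_++\frac{\beta_1}\pi,\,a_-+\frac{\beta_1}\pi;\,1+\frac{\beta_1}\pi;\,z\big)}{{}_2F_1\big(a_+,\,a_-;\,1-\frac{\beta_1}\pi;\,z\big)},
\qquad a_\pm=\frac{\pi-\beta_1-\beta_2\pm\beta_3}{2\pi},
\end{equation}
where the constant is fixed by $\zeta(1)=\zeta_1(p_2)$. Let $z(x):=X^{-1}(x/|x|)$. Differentiating $\zeta_1(x)$ gives, in the orthonormal frame formed by the axes of $p_1^\perp\simeq\mathbb C$ and by $p_1$,
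\begin{equation}\label{eq:N}
\nabla z(x)=\frac{N(z(x))}{|x|},\qquad N:=\frac{\big(1-\zeta^2,\ i(1+\zeta^2),\ -2\zeta\big)}{2\zeta'} .
\end{equation}
Thus $N$ is holomorphic. With the scalar product extended bilinearly, $N\cdot N=0$ and $N\cdot X=0$.

Let $I_1=(0,1)$, $I_2=(1,\infty)$ and $I_3=(-\infty,0)$. The interval $I_k$ is mapped onto the side from $p_k$ to $p_{k+1}$, which lies in $F_{k+2}$. On $I_k$ put $\sigma:=|X'|$. By conformality,
\begin{equation}\label{eq:rN}
N=\frac{\tau+in_{k+2}}\sigma,\qquad N\cdot r=\frac{\tan\theta+i}\sigma=\frac{ie^{-i\theta}}{\sigma\cos\theta}\qquad\text{on }I_k .
\end{equation}
Functions on $\Omega$, or of $z$, are extended to $C\setminus\{0\}$ as homogeneous functions of degree $0$. Harmonic functions of $z$ then become harmonic functions of $x$.

\paragraph{Boundary value problem}
The argument of $G$ is the Poisson integral of $-\theta$, and $\sup|\theta|<\pi/2$. Hence $h>0$. Since $\theta$ is analytic on each $I_k$, the function $G$ extends across $I_k$, and $G=|G|e^{-i\theta}$ there. So~\eqref{eq:rN} becomes
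\begin{equation}\label{eq:key}
N\cdot r=\frac{iG}{\sigma h}\qquad\text{on }I_1\cup I_2\cup I_3 .
\end{equation}

\begin{lemma}[Oblique derivative problem]\label{lem:bvp}
\emph{(i)} Near $p_k$ we have $|G|\asymp\rho^{-\alpha_k}$. In particular the integrals in~\eqref{eq:d} converge.

\emph{(ii)} Let $b$ be a real function on $\partial\Omega$, analytic on each side up to its endpoints, with $\int_{\partial\Omega}bh=0$. Define $P$, up to a constant, by
\[
P'(z)=-\frac1{\pi G(z)}\int_\R\frac{(bh\sigma)(t)}{t-z}\,\dd t .
\]
Then $r\cdot\nabla\Re P=b$ on the open sides of $\Omega$, and $|\nabla^jP|\leq K\rho^{\gamma+\eta-j}$ on $\Omega$ for $j=1,2,3$.
\end{lemma}

\begin{proof}
Under a real M\"obius change of variable, $\log G$ keeps its form up to a real constant. The formula for $\dd P$ also keeps its form, because $\int bh=0$. We may therefore assume $z_k=0$. By Schwarz reflection, $\zeta=\zeta_k\circ X$ is $z^{\beta_k/\pi}$ times a non-vanishing holomorphic function near $0$.

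We use the following estimate. Suppose that, on each side of $0$, a density extends holomorphically to a thin sector around the real axis and is $O(|t|^{a-1})$ there, with $a>0$. Near $0$, rotate both halves of the contour slightly into the lower half-plane. Then $|t-z|\geq(|t|+|z|)/K$ for small $z$ in a sector slightly wider than the upper half-plane. So the Cauchy integral of the density extends to this sector. It is bounded there if $a>1$, and it is $O(|z|^{a'-1})$ for every $a'<\min(a,1)$.

On each side of $0$, $\theta$ is an analytic function of $|\zeta|$, with limit $\pi/2-\delta_k$ on the right and $\varepsilon_k-\pi/2$ on the left. The jump contributes $-(\alpha_k\beta_k/\pi)\log z$ to $\log G$. The remainder is bounded, by the estimate with $a=1+\beta_k/\pi$. This proves (i), even in the wider sector.

The density $bh\sigma=b\sigma Ge^{i\theta}\cos\theta$ now satisfies the hypothesis of the estimate with $a=(1-\alpha_k)\beta_k/\pi$, which is positive by~\eqref{eq:H}. Since $\alpha_k+\min(a,1)\pi/\beta_k=\min(1,\lambda_k)$, we get $\zeta\,\dd P/\dd\zeta=O(|\zeta|^{\gamma_k+\eta})$ in a sector wider than $\{0\leq\arg\zeta\leq\beta_k\}$. Cauchy's inequalities give the bounds near $p_k$.

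Finally, the density is analytic on each $I_k$, so $P$ extends across it. Plemelj's formula gives $\Re(iGP')=bh\sigma$ there. By~\eqref{eq:key} this reads $r\cdot\nabla\Re P=\Re(P'\,N\cdot r)=b$.
\end{proof}

\begin{lemma}[Adjoint relation]\label{lem:bar}
If $g$ is smooth in a neighbourhood of $\Omega$, then $\int_{\partial\Omega}(r\cdot\nabla g)h=-\int_\Omega h\,\Delta g$. Consequently, for every unit vector $q\notin-\Omega$,
\begin{equation}\label{eq:single}
(\ed-2)\int_\Omega h=\int_{\partial\Omega}\frac{r\cdot(X+q)}{1+q\cdot X}\,h .
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:key} we have $(r\cdot\nabla g)h\sigma=\Re(2iG\,\partial_zg)$ on the real axis. Stokes' formula turns the integral of this function into $-4\iint h\,\partial_z\partial_{\bar z}g=-\int_\Omega h\Delta g$. Small arcs of radius $\rho$ around $p_k$ contribute $O(\rho^{1-\alpha_k})$, which tends to $0$. For~\eqref{eq:single}, take $g=\log(|x|+q\cdot x)-\log|x|$. Its first term is harmonic, so $\Delta g=-1$ on $\Omega$.
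\end{proof}

\paragraph{It\^o's formula across the edges}

\begin{definition}[Admissible function]
A continuous function $U$ on $C\setminus\{0\}$ is \emph{admissible of order $p$} if its restriction to each edge is smooth, if it is smooth off the edges up to the faces, and if
\[
|\nabla^jU|\leq K|x|^{p-j}\rho^{\gamma+\eta-j},\qquad j=1,2,3,
\]
outside each neighbourhood of the origin.
\end{definition}

\begin{lemma}[Barrier]\label{lem:barrier}
There is a continuous function $\Psi\geq0$ on $C\setminus\{0\}$, homogeneous of degree $0$, which vanishes exactly on the edges, is smooth elsewhere, and satisfies off the edges
\[
|x|^2\Delta\Psi\geq\rho^{\gamma-2}-K\ \text{ in }C,\qquad |x|\,r_i\cdot\nabla\Psi\geq\rho^{\gamma-1}+2|r_i|\Psi\ \text{ on }F_i .
\]
Near $p_k$ we have $\Psi=\psi_k(\zeta_k)$, where $\psi_k$ is homogeneous of degree $\gamma_k$ in the wedge, with positive Laplacian and positive derivatives in the directions of reflection.
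\end{lemma}

\begin{proof}
Take $a<\gamma_k$ in~\eqref{eq:va} and let $\psi_k$ be a large multiple of $v_a^{\gamma_k/a}$. It has the stated planar properties. The map $\zeta_k$ is conformal, and $r_i\cdot\nabla\zeta_k=r_i^\perp/2+O(\rho)$ on $\Omega$. Hence $\psi_k(\zeta_k)$ satisfies both inequalities near $p_k$.

Extend these three functions to a smooth positive function on $\Omega\setminus\{p_1,p_2,p_3\}$. The boundary inequality can fail only on a compact part of each open side. To restore it on $F_i$, add a large multiple of $\chi_i\,n_i\cdot x/|x|$, where the cutoff $\chi_i\geq0$ equals $1$ on that compact part and vanishes near the other two sides. The interior inequality then holds for $K$ large.
\end{proof}

We define
\[
A_t:=\int_0^t\frac{\dd s}{|Z_s|^2},\qquad
H_t:=\int_0^t\mathbf 1_{\{\rho>0\}}\frac{\rho^{\gamma-2}}{|Z_s|^2}\,\dd s+\sum_i\int_0^t\mathbf 1_{\{\rho>0\}}\frac{\rho^{\gamma-1}}{|Z_s|}\,\dd L^i_s,
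\]
where $\rho$ and $\gamma$ are evaluated at $Z_s$. Item (ii) below is the boundary property of Reiman and Williams~\cite{RW}, which our argument recovers along the way.

\begin{proposition}[It\^o's formula]\label{prop:ito}
Let $\mu=0$.
\begin{enumerate}
\item[(i)] For every stopping time $T'\leq T$ we have $\E H_{T'}\leq K(1+\E A_{T'})$.
\item[(ii)] Before $T$, the measures $\dd t$ and $\dd L^i_t$ do not charge the times at which $Z$ is on an edge.
\item[(iii)] If $U$ is admissible, then on $[0,T)$
\[
\dd U(Z_t)=\nabla U(Z_t)\cdot\dd B_t+\tfrac12\Delta U(Z_t)\,\dd t+\sum_ir_i\cdot\nabla U(Z_t)\,\dd L^i_t .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varphi_\epsilon$ be smooth convex functions vanishing near $0$, with $0\leq\varphi_\epsilon'\leq1$ and $\varphi'_\epsilon\to1$ on $(0,\infty)$. Then $\varphi_\epsilon(\Psi)$ is smooth on $C\setminus\{0\}$ and bounded by $\sup\Psi$. Apply the usual It\^o formula to it, localise, take expectations and discard the non-negative term containing $\varphi''_\epsilon$. Lemma~\ref{lem:barrier} and Fatou's lemma give (i). In particular $H_t<\infty$ for $t<T$.

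Now let $U$ vanish on the edges and satisfy $|\nabla^jU|\leq K\rho^{\gamma-j}$ for $j=0,1,2$, locally in $C\setminus\{0\}$. Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The smooth functions $\chi(\rho/\epsilon)U$ satisfy the same bounds, uniformly in small $\epsilon$. Since $H_t<\infty$ and $\rho^{2\gamma-2}\leq K\rho^{\gamma-2}$, dominated convergence gives the formula of (iii) for $U$, with $\mathbf 1_{\{\rho>0\}}$ inserted in each term.

Apply this to a smooth $U$ which equals $l_k$ near the $k$th edge for each $k$, and subtract the result from the usual It\^o formula. We obtain
\[
\int_0^t\mathbf 1_{\{\rho=0\}}\nabla U\cdot\dd B+\sum_i\int_0^t\mathbf 1_{\{\rho=0\}}\,r_i\cdot\nabla U\,\dd L^i=0 .
\]
The martingale part and the finite variation part must both vanish. As $l_k$ is positive on $r_{k+1}$ and $r_{k+2}$, this proves (ii). Finally, an admissible function is the sum of a smooth function and of a function of the kind just treated, which gives (iii).
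\end{proof}

\section{Effective dimension and absorption criterion}\label{sec:hit}

\subsection{The criterion}

\begin{proposition}[Logarithmic solution]\label{prop:u}
There is an admissible function $u$ of order $0$ such that $u-\log|x|$ is bounded and homogeneous of degree $0$, and such that, off the edges,
\[
\Delta u=\frac{\ed-2}{|x|^2}\ \text{ in }C,\qquad r_i\cdot\nabla u=0\ \text{ on }F_i .
\]
\end{proposition}

\begin{proof}
Fix $q\in\Omega$ and let $g=\log(1+q\cdot x/|x|)$, so that $\Delta g=-|x|^{-2}$. On $\partial\Omega$ put $b:=-r\cdot X-(3-\ed)\,r\cdot\nabla g$. By~\eqref{eq:d} and Lemma~\ref{lem:bar},
\[
\int_{\partial\Omega}bh=-(\ed-3)\int_\Omega h-(3-\ed)\int_\Omega h=0 .
\]
Let $P$ be given by Lemma~\ref{lem:bvp}. Since $\Delta\log|x|=|x|^{-2}$, the function $u:=\log|x|+(3-\ed)g+\Re P$ has all the required properties.
\end{proof}

The limit~\eqref{eq:lln} below is the one satisfied by a Bessel process of dimension $\ed$, which explains the name of this parameter.

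\begin{theorem}[Absorption criterion]\label{thm:hit}
Assume~\eqref{eq:H} and let $x\in C\setminus\{0\}$. For every drift $\mu$, we have $\Pb_x(T<\infty)>0$ if and only if $\ed<2$. If $\mu=0$, then almost surely $A_T=\infty$ and
\begin{equation}\label{eq:lln}
\lim_{t\uparrow T}\frac{\log|Z_t|}{A_t}=\frac{\ed-2}2 .
\end{equation}
Moreover, if $\mu=0$, the following hold almost surely:
\begin{enumerate}
\item[(i)] if $\ed<2$, then $T<\infty$;
\item[(ii)] if $\ed=2$, then $T=\infty$, $\liminf|Z_t|=0$ and $\limsup|Z_t|=\infty$;
\item[(iii)] if $\ed>2$, then $T=\infty$ and $|Z_t|\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mu=0$. By Propositions~\ref{prop:ito} and~\ref{prop:u},
\[
u(Z_t)=u(x)+\mathcal M_t+\tfrac12(\ed-2)A_t,\qquad\mathcal M_t:=\int_0^t\nabla u(Z_s)\cdot\dd B_s .
\]
Since $x\cdot\nabla u=1$ and $u$ is admissible, $A_t\leq\langle\mathcal M\rangle_t\leq KH_t$. With $T_a:=T\wedge\inf\{t:A_t\geq a\}$ we thus have
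\begin{equation}\label{eq:bracket}
\E\langle\mathcal M\rangle_{T_a}\leq K(1+a).
\end{equation}
On the event $\{A_T<\infty\}$, it follows that $\mathcal M_t$ converges as $t\uparrow T$, and so $\log|Z_t|$ stays bounded. This forces $T=\infty$ and then $A_T=\infty$. Hence this event is negligible.

By~\eqref{eq:bracket} and Doob's inequality, $\Pb(\sup_{t\leq T_{2^n}}|\mathcal M_t|>\epsilon2^n)\leq K\epsilon^{-2}2^{-n}$. The Borel--Cantelli lemma gives $\mathcal M_t/A_t\to0$, which proves~\eqref{eq:lln}.

If $\ed<2$, then $|Z_{T_a}|$ decays exponentially in $a$, and $T=\int_0^\infty|Z_{T_a}|^2\dd a$ is finite. If $\ed>2$, then $|Z_t|\to\infty$ as $t\uparrow T$, so $T=\infty$. If $\ed=2$, then $u(Z)$ is a continuous local martingale on $[0,T)$ with infinite bracket. It oscillates between $-\infty$ and $+\infty$, which gives (ii).

For general $\mu$, apply Girsanov's theorem on the canonical space of $(B,Z,L)$, with $Z$ and $L$ stopped at $T$. It gives a driftless solution whose law is equivalent to that of $Z$ on every bounded time interval. The first assertion follows.
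\end{proof}

\subsection{Faces of codimension three and quadruple collisions}

\begin{corollary}[Orthants of any dimension]\label{cor:faces}
Let $Z$ be a semimartingale reflected Brownian motion in $\R_+^n$, started in the interior, with any drift, positive-definite covariance $\Sigma$ and completely-$\mathcal S$ reflection matrix $R$. Let $I$ be a set of three indices. The open face $\{x_i=0\text{ for }i\in I,\ x_j>0\text{ for }j\notin I\}$ is visited with positive probability if and only if the effective dimension $\ed_I$ of the principal submatrices $(\Sigma_I,R_I)$ is less than $2$.
\end{corollary}

\begin{proof}
By Girsanov's theorem we may take zero drift. Let $Z'$ be the process obtained by keeping only the reflection terms indexed by $I$. Its coordinates $Z'_I$ form a reflected Brownian motion in the octant with data $(\Sigma_I,R_I)$, which satisfy~\eqref{eq:H}. By uniqueness in law~\cite{TW}, $Z$ and $Z'$ have the same law until a coordinate outside $I$ vanishes.

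Suppose $\ed_I\geq2$. The process spends zero time on the boundary. So any visit to the open face is preceded by a rational time at which $Z_I\ne0$, and from which the other coordinates stay positive until the visit. By the Markov property and Theorem~\ref{thm:hit}, this has probability $0$.

Suppose $\ed_I<2$. Then $Z'_I$ reaches $0$ almost surely. For each starting value of $Z_I$, the face is therefore visited with positive probability once the other starting coordinates are large enough. These starting points form a set of positive Lebesgue measure. The law of $Z_1$ charges this set, since it dominates that of Brownian motion killed on the boundary.
\end{proof}

Consider competing Brownian particles $Y_1\leq Y_2\leq\cdots$, finite in number, where the particle of rank $k$ has variance $v_k>0$. The gaps form a reflected Brownian motion with tridiagonal data~\cite{BS}:
\[
R_{kk}=1,\quad R_{k,k\pm1}=-\tfrac12,\qquad\Sigma_{kk}=v_k+v_{k+1},\quad\Sigma_{k,k+1}=-v_{k+1}.
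\]
By Corollary~\ref{cor:faces}, four consecutive particles meet with positive probability, all other gaps being non-zero, if and only if the value of $\ed$ computed from their four variances is less than $2$.

\begin{example}[Variances $(1,1,1,v)$]
Let $\bar Y$ be the mean of $Y_1,Y_2,Y_3$, let $y=(Y_k-\bar Y)_{k\leq3}$ and let $\nu=3/(3v+1)$. In the coordinates $x=(y,\sqrt\nu\,(Y_4-\bar Y))$ the covariance is the identity, the reflection on $F_1$ and $F_2$ is normal, and $p_3=(0,1)$. With $q=p_3$, only the face $F_3=\{Y_3=Y_4\}$ contributes to~\eqref{eq:single}.

The vector $r_3$ is a positive multiple of $\big((\frac13,\frac13,-\frac23),\frac43\sqrt\nu\big)$. At a point $x=(y,\sqrt\nu\,y_3)$ of $F_3$ with $|y|=1$, we have $\frac16\leq y_3^2\leq\frac23$, and the integrand has the sign of
\[
\big(\tfrac43\nu-1\big)y_3+\tfrac43\sqrt{\nu(1+\nu y_3^2)},\qquad\text{that is, of}\qquad\tfrac{16}3-(3v-7)y_3^2 .
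\]
So there is no quadruple collision if $v\leq5$, and there is one with positive probability if $v\geq13$. In between, the sign of the integral~\eqref{eq:single} decides. For $v\geq13$ the event $Y_1=Y_2=Y_3$ can thus occur although $v_1+v_3\leq2v_2$. Bruggeman and Sarantsev~\cite[Section~1.2]{BS} asked whether this local concavity rules out the collision, and the answer is no.
\end{example}

\section{Mean absorption time via a Weierstrass representation}\label{sec:mean}

In this section $\mu=0$. We look for a positive homogeneous function of degree $2$ with constant Laplacian which satisfies the boundary conditions.

\paragraph{An alternative for the reflection matrix}
Inequalities between vectors are understood coordinatewise.

\begin{lemma}[Alternative]\label{lem:alt}
Exactly one of the following holds:
\begin{enumerate}
\item[(A)] there is $y>0$ with $R^\intercal y\geq0$;
\item[(B)] $R$ is invertible and $S:=-R^{-1}$ has positive entries.
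\end{enumerate}
In case \emph{(B)} we have $\lambda_k>1$ and $S_{kk}S_{k+1,k+1}<S_{k,k+1}S_{k+1,k}$ for every $k$.
\end{lemma}

\begin{proof}
The two cases exclude each other, since in case (B) we have $y=-S^\intercal R^\intercal y$. The form $l_k$ is a positive combination of $n_{k+1},n_{k+2}$ and is positive on $r_{k+1},r_{k+2}$. Therefore
\begin{equation}\label{eq:star}
v\geq0,\ v\neq0,\ v_k=0\quad\Longrightarrow\quad(Rv)_i>0\text{ for some }i\neq k .
\end{equation}
Suppose (A) fails. By Farkas' lemma there is $v\geq0$ with $Rv\leq0$ and $Rv\neq0$, and $v>0$ by~\eqref{eq:star}. If $R$ had a kernel, we could move $v$ along it to the boundary of the orthant, contradicting~\eqref{eq:star}. So $S$ exists. Let $y\geq0$ be non-zero. The image under $S$ of the segment from $-Rv$ to $y$ starts at $v>0$, and by~\eqref{eq:star} it never meets the boundary of the orthant. Hence $Sy>0$, which is (B).

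In case (B), the minors $1-R_{k+1,k+2}R_{k+2,k+1}=-S_{kk}\det R$ are non-zero and have a common sign. Since $RS=-\mathrm{Id}$, each row of $R$ has a negative entry $R_{ij}$. Applying~\eqref{eq:star} with $v_i=-R_{ij}$ and $v_j=1$ gives $1-R_{ij}R_{ji}>0$. So all three minors are positive and $\det R<0$. By Jacobi's identity, the $2\times2$ principal minors of $S$ equal $1/\det R<0$. Finally,
\[
1-R_{k+1,k+2}R_{k+2,k+1}=1-\frac{\sin(\beta_k-\delta_k)\sin(\beta_k-\varepsilon_k)}{\sin\delta_k\sin\varepsilon_k}=\frac{\sin\beta_k\,\sin((\lambda_k-1)\beta_k)}{\sin\delta_k\sin\varepsilon_k},
\]
and $|(\lambda_k-1)\beta_k|<\pi$ by~\eqref{eq:H}. Thus $\lambda_k>1$.
\end{proof}

\paragraph{Construction of the solution}
Assume (B). We set
\[
\Phi(z):=\frac1{z^2(1-z)^2G(z)},\qquad J_k:=-\Re\int_{I_k}(N\cdot e_k)(N\cdot e_{k+1})\Phi\,\dd z,\qquad \ell_k:=\sum_jS_{kj}n_j ,
\]
so that $\ell_k\cdot e_j=S_{kj}$, and $\ell_k\cdot r_j=0$ for $j\ne k$. We also set
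\begin{align*}
f&:=S_{12}S_{23}S_{31}-S_{21}S_{32}S_{13},\\
c_k&:=J_kS_{k+1,k+2}S_{k+2,k}+J_{k+1}S_{k+1,k}S_{k+2,k}+J_{k+2}S_{k+1,k}S_{k+2,k+1}.
\end{align*}
Direct expansions give the two identities
\begin{equation}\label{eq:ident}
c_kS_{k,k+1}-c_{k+1}S_{k+1,k}=fJ_k,\qquad f=\frac{R_{12}R_{23}R_{31}-R_{21}R_{32}R_{13}}{(\det R)^2}.
\end{equation}
We define a linear map $M(z)$ of $\R^3$ and a function $w$ by
\begin{equation}\label{eq:M}
M(z)e_k:=c_k\ell_k+f\,\Re\int_{z_k}^z(N\cdot e_k)\,N\,\Phi\,\dd z,\qquad w(x):=\tfrac12\,x\cdot M(z(x))\,x .
\end{equation}
Our second key parameter is the trace of $M$ at the point $z=i$:
\begin{equation}\label{eq:kappa}
\kappa:=\sum_{k=1}^3\left(c_k(S\Sigma)_{kk}+f\,\Re\int_{z_k}^{i}(N\cdot e_k)(N\cdot n_k)\,\Phi\,\dd z\right).
\end{equation}

\begin{proposition}[Solution of degree two]\label{prop:w}
In case \emph{(B)} these integrals converge, and $J_k>0$ and $c_k>0$. The function $w$ is admissible of order $2$ and of class $\mathcal C^1$ on $C$, with $\nabla w(e_k)=c_k\ell_k$. Off the edges,
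\[
\nabla^2w=M,\qquad\Delta w=\kappa,\qquad r_i\cdot\nabla w=0\ \text{ on }F_i .
\]
\end{proposition}

\begin{proof}
The cubic differential $\dd z^3/(z^2(1-z)^2)$ has a double pole at each $z_k$. By Lemma~\ref{lem:bvp}(i), in the coordinate $\zeta=\zeta_k$ we therefore have $\Phi\,\dd z^3=\widetilde\Phi\,\dd\zeta^3$ with $\widetilde\Phi=O(|\zeta|^{\lambda_k-3})$. Moreover
\[
\Phi\,N\otimes N\,\dd z=\widetilde\Phi\,\widetilde N\otimes\widetilde N\,\dd\zeta,\qquad\widetilde N:=|x|\nabla\zeta_k .
\]
As in~\eqref{eq:N}, $\widetilde N$ is bounded and $\widetilde N\cdot p_k=-\zeta$. Since $\lambda_k>1$, each of the above integrals containing the factor $N\cdot e_k$ converges at $z_k$. For some $\lambda\in(1,2)$ we also obtain, on $\Omega$,
\begin{equation}\label{eq:Mbound}
\nabla M=O(\rho^{\lambda-3}),\qquad M=O(\rho^{\lambda-2}).
\end{equation}
On $I_k$ we have
\begin{equation}\label{eq:signs}
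\Re\Phi>0,\qquad N\cdot e_k=\frac{\tau\cdot e_k}\sigma<0,\qquad N\cdot e_{k+1}=\frac{\tau\cdot e_{k+1}}\sigma>0 .
\end{equation}
Hence $J_k>0$ and $c_k>0$.

Write $M_{jk}:=e_j\cdot Me_k$. By~\eqref{eq:ident}, $M_{k+1,k}-M_{k,k+1}=c_kS_{k,k+1}-c_{k+1}S_{k+1,k}-fJ_k=0$, so $M$ is symmetric. By construction,
\begin{equation}\label{eq:dM}
\dd M=f\,\Re(\Phi\,N\otimes N\,\dd z).
\end{equation}
Since $N\cdot x=0$, we have $(\dd M)x=0$. This gives $\nabla w=Mx$ and then $\nabla^2w=M$. Since $N\cdot N=0$, the trace of $M$ is constant, so $\Delta w=\kappa$. Near the $k$th edge, $Me_k\to c_k\ell_k$ and $Mx^\perp\to0$ by~\eqref{eq:Mbound}. So $\nabla w$ extends continuously to the edges, and~\eqref{eq:Mbound} shows that $w$ is admissible.

On $I_k$, the number $(N\cdot r_{k+2})\Phi$ is purely imaginary by~\eqref{eq:key}, while $N\cdot e_k$ and $N\cdot e_{k+1}$ are real. By~\eqref{eq:dM}, $r_{k+2}\cdot Me_j$ is constant on $I_k$ for $j=k,k+1$. Its limit at $z_j$ is $c_j\,\ell_j\cdot r_{k+2}=0$. Hence $r_{k+2}\cdot Mx=0$ on $F_{k+2}$.
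\end{proof}

The next result holds whatever the sign of $\kappa$. This is why the sign of one number decides the finiteness of $\E T$.

\begin{proposition}[Positivity]\label{prop:pos}
In case \emph{(B)} we have $w>0$ on $C\setminus\{0\}$.
\end{proposition}

\begin{proof}
\emph{The boundary.} Write $w_j:=e_j\cdot\nabla w$, and let $x=x_ke_k+x_{k+1}e_{k+1}\in F_{k+2}$. By~\eqref{eq:signs} and~\eqref{eq:dM}, $M_{k,k+1}$ is monotone along $I_k$. Its end values are $c_kS_{k,k+1}$ and $c_{k+1}S_{k+1,k}$, so it is positive. Thus $w_k$ increases with $x_{k+1}$, and $w_{k+1}$ increases with $x_k$. Starting from the edges we get $w_j\geq x_jc_jS_{jj}$ for $j=k,k+1$. By Euler's relation, $2w=x_kw_k+x_{k+1}w_{k+1}>0$ on $F_{k+2}\setminus\{0\}$.

\emph{A direction of monotonicity.} We claim that there is a vector $a=\sum a_ke_k$, with all $a_k>0$, such that $a\cdot\nabla w\geq0$ on $\partial C$. Suppose first that $f\geq0$. Along $I_k$, the entries $M_{kk}$ and $M_{k+1,k+1}$ are then non-decreasing, and $M_{k,k+1}$ is non-increasing. Comparing them with their end values gives, on $F_{k+2}$,
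\begin{align*}
w_k&=x_kM_{kk}+x_{k+1}M_{k,k+1}\geq x_kc_kS_{kk}+x_{k+1}c_{k+1}S_{k+1,k},\\
w_{k+1}&=x_kM_{k,k+1}+x_{k+1}M_{k+1,k+1}\leq x_kc_kS_{k,k+1}+x_{k+1}c_{k+1}S_{k+1,k+1}.
\end{align*}
With the last inequality of Lemma~\ref{lem:alt}, this yields $S_{kk}w_{k+1}\leq S_{k,k+1}w_k$. So $s:=w_{k+1}/S_{k,k+1}$ and $s':=w_k-sS_{kk}$ are non-negative. Moreover
\[
\nabla w=s\,\ell_k+s'\,(n_k-R_{k,k+2}\,n_{k+2}),
\]
because both sides have the same scalar products with the basis $e_k,e_{k+1},r_{k+2}$. As $a\cdot\ell_k>0$, it suffices to solve
\[
a_k\geq R_{k,k+2}\,a_{k+2},\qquad a_k>0,\qquad k=1,2,3.
\]
If one of $R_{13},R_{21},R_{32}$ is non-positive, one inequality is automatic and the other two can be satisfied in turn. Otherwise $R_{12},R_{23},R_{31}$ are all negative, since each row of $R$ has a negative entry. Then $f<0$ by~\eqref{eq:ident}, which is excluded.

If $f<0$, the monotonicities are reversed. The same argument shows that $\nabla w$ is a non-negative combination of $\ell_{k+1}$ and $n_{k+1}-R_{k+1,k+2}\,n_{k+2}$. By~\eqref{eq:ident}, one of $R_{12},R_{23},R_{31}$ is now non-positive. The claim follows in this case too.

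\emph{The interior.} The function $a\cdot\nabla w$ is harmonic, continuous on $C$ and homogeneous of degree $1$. Let $l(x)=x_1+x_2+x_3$. If $(a\cdot\nabla w)/l$ had a negative minimum $-m$, then $a\cdot\nabla w+ml$ would be a non-negative harmonic function with an interior zero and positive values on $\partial C\setminus\{0\}$, which is impossible. So $a\cdot\nabla w\geq0$ in $C$. It is positive on the edges, hence also in the interior. From an interior point $x$, the half-line of direction $-a$ meets $\partial C$ at some point $x'$, and $w(x)>w(x')\geq0$.
\end{proof}

\paragraph{The mean absorption time}
To treat the two cases of Lemma~\ref{lem:alt} together, we put
\[
W:=\Big(\sum_iy_ix_i\Big)^2\ \text{ in case (A)},\qquad W:=w\ \text{ in case (B)}.
\]
In both cases $W$ is admissible of order $2$, $W\asymp|x|^2$, $|\nabla W|\leq K|x|$, and $r_i\cdot\nabla W\geq0$ on $F_i$. Its Laplacian is a constant, which is negative exactly when~\eqref{eq:P} holds. We also fix a smooth concave function $\phi$ with $\phi(s)=s$ for $s\leq1$ and $\phi$ constant for $s\geq2$, and set $\phi_Q(s):=Q\phi(s/Q)$.

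\begin{theorem}[Mean absorption time]\label{thm:mean}
Assume~\eqref{eq:H} and $\mu=0$, and let $x\in C\setminus\{0\}$. Then $\E_xT<\infty$ if and only if~\eqref{eq:P} holds. In this case
\[
\E_xT=-\frac{2w(x)}\kappa,
\]
with $w$ and $\kappa$ given by~\eqref{eq:M} and~\eqref{eq:kappa}. In particular $\E_{e_k}T=-c_kS_{kk}/\kappa$.
\end{theorem}

\begin{proof}
Under~\eqref{eq:P}, Propositions~\ref{prop:ito}, \ref{prop:w} and~\ref{prop:pos} show that $w(Z_t)+|\kappa|t/2$ is a non-negative local martingale on $[0,T)$. Hence $\E_xT\leq2w(x)/|\kappa|$.

Conversely, suppose that $\E_xT<\infty$. Apply It\^o's formula to $\phi_Q(W(Z_t))$. The stochastic integral has a bounded integrand, and the boundary terms are non-negative. Therefore
\[
0\geq\phi_Q(W(x))+\frac12\,\E_x\int_0^T\Big(\phi_Q'(W)\Delta W+\phi_Q''(W)|\nabla W|^2\Big)(Z_t)\,\dd t,
\]
with equality in case (B). We have $|\phi''_Q(W)|\,|\nabla W|^2\leq K\mathbf 1_{\{W\geq Q\}}$. Letting $Q\to\infty$ gives $0\geq W(x)+\frac12\Delta W\,\E_xT$, again with equality in case (B). As $W(x)>0$, this forces $\Delta W<0$, which is~\eqref{eq:P}, and the formula follows.
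\end{proof}

When $R_{12}R_{23}R_{31}=R_{21}R_{32}R_{13}$ we have $f=0$, and $w$ is a quadratic form. For instance, for a symmetric $R$ in case (B), the criterion is $\tr(S\Sigma)<0$, and then $\E_xT=-\sum_{j,k}S_{jk}x_jx_k/\tr(S\Sigma)$. When $f\neq0$ the Hessian $M$ is not constant, so the mean absorption time is not a polynomial.

\section{Random walks in the octant via Lyapunov functions}\label{sec:walk}

Let $(\Xi_n)$ be an irreducible Markov chain on $\mathbb Z_+^3$ with bounded jumps, whose law depends only on the set of vanishing coordinates. We assume the following.
\begin{itemize}
\item In the interior, the jump is centred and has a positive-definite covariance.
\item When only the $i$th coordinate vanishes, the mean jump has a positive $i$th coordinate.
\item From a non-zero point of an axis, the chain leaves this axis with positive probability.
\end{itemize}
After a linear change of variables, the chain lives on a lattice in a cone $C$ and its interior covariance is the identity. Its mean jump on the open face $F_i$ is a positive multiple of a vector $r_i$ with $n_i\cdot r_i=1$. We assume that these data satisfy~\eqref{eq:H}.

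Write $\D V(x):=\E_xV(\Xi_1)-V(x)$. Let $\mathcal LV$ be $\frac12\Delta V$ in the interior, the derivative of $V$ along the mean jump on the open faces, and $0$ on the edges. We put $d(x):=1+|x|\rho(x)$ and
\[
m(x):=|x|^{-\gamma}d^{\gamma-2}\ \text{ in the interior},\qquad m(x):=|x|^{-\gamma}d^{\gamma-1}\ \text{ on }\partial C .
\]
Thus $m\geq|x|^{-2}/K$ everywhere and $m\geq|x|^{-1}/K$ on $\partial C$. By a \emph{weight} we mean one of the functions $\omega=|x|^p$ with $|p|\leq2$, or $\omega=|x|^2/(1+|x|^2/Q)$ with $Q\geq1$. Weights satisfy $|\nabla\omega|\leq2\omega/|x|$ and $|\nabla^j\omega|\leq K\omega/|x|^j$ for $j=2,3$, with a common $K$. All estimates below concern lattice points outside a finite set.

\begin{lemma}[Discrete estimates]\label{lem:discrete}
\emph{(i)} If $U$ is admissible of order $p$, then $\D U=\mathcal LU+O(|x|^{p-\eta}m)$, and the increments of $U$ are $O(|x|^{p-\gamma}d^{\gamma-1})$.

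\emph{(ii)} There is a bounded function $\widetilde\Psi\geq0$, with increments $O(|x|^{-\gamma}d^{\gamma-1})$, such that for every weight
\[
\D(\omega\widetilde\Psi)\geq\omega\,\big(m-K_0|x|^{-2}\big).
\]
The constant $K_0$ and the exceptional finite set do not depend on $\omega$.
\end{lemma}

\begin{proof}
(i) Where $d$ is large, use Taylor's formula, to second order in the interior and to first order on the faces. Where $d$ is bounded, $m\asymp|x|^{-\gamma}$. Integrating the bound on $\nabla U$ shows that the increments are $O(|x|^{p-\gamma-\eta})$ there. So is $\mathcal LU$, because lattice points off the edges stay at a positive distance from them.

(ii) Near the $k$th edge, the projection $\Xi^\perp$ is a reflected walk in a wedge. By Lemma~\ref{lem:barrier} and Taylor's formula, there is $Q_0$ such that this planar walk satisfies $\D\psi_k>0$ on $\{\psi_k\geq Q_0\}$. It also satisfies $\D(l_k^2)>0$ everywhere. Indeed $l_k\geq0$, $\D l_k\geq0$, and the increment of $l_k$ is non-zero with positive probability. Choose $\epsilon>0$ such that $\epsilon l_k^2\leq1$ within one jump of $\{\psi_k\leq Q_0+1\}$, and set
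\[
\widetilde\psi_k:=\max\big(\psi_k,\ Q_0+\min(\epsilon l_k^2,1)\big).
\]
At each point, the function achieving the maximum has positive drift, so $\D\widetilde\psi_k>0$ everywhere. Also $\widetilde\psi_k=\psi_k$ outside a bounded set.

Near the $k$th edge we have $\Psi=(|x|+x\cdot p_k)^{-\gamma_k}\psi_k(x^\perp)$. We define $\widetilde\Psi$ by replacing $\psi_k$ with $\widetilde\psi_k$ in this expression, and by $\widetilde\Psi=\Psi$ elsewhere.

For $d\geq d_0$ with $d_0$ large, we have $\D(\omega\widetilde\Psi)=\mathcal L(\omega\Psi)+O(\omega m/d)$. Lemma~\ref{lem:barrier} gives $\mathcal L(\omega\Psi)\geq\omega(m/K-K|x|^{-2})$; on the faces, the term $2|r_i|\Psi$ absorbs the derivative of $\omega$. For $d\leq d_0$, the projection $x^\perp$ takes finitely many values, and $\omega\,(|x|+x\cdot p_k)^{-\gamma_k}$ changes by a factor $1+O(1/|x|)$ in one jump. So $\D(\omega\widetilde\Psi)\geq\omega|x|^{-\gamma}/K$ there. Multiplying $\widetilde\Psi$ by a constant concludes the proof.
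\end{proof}

\begin{theorem}[Classification of zero-drift walks]\label{thm:walk}
Under the above assumptions, the chain is transient if and only if $\ed>2$, and positive recurrent if and only if~\eqref{eq:P} holds. In all other cases it is null recurrent.
\end{theorem}

\begin{proof}
We use three classical criteria for irreducible chains~\cite[Chapter~2]{FMM}, in which the drift inequalities are required outside a finite set. The chain is recurrent if $\D V\leq0$ for some $V\to\infty$. It is transient if $\D V\leq0$ for some positive $V\to0$. It is positive recurrent if $\D V\leq-\epsilon<0$ for some $V$ bounded below. Let $0<s<\eta/3$.

\emph{Recurrence when $\ed\leq2$.} Let $U=u-e^{-su}$. Since $|\nabla u|\geq1/|x|$, we have $\Delta U\leq-|x|^{-2-s}/K$. For $V=U-|x|^{-2s}\widetilde\Psi$, Lemma~\ref{lem:discrete} gives
\[
\D V\leq\mathcal LU+K|x|^{-\eta}m-|x|^{-2s}m+K_0|x|^{-2-2s}.
\]
This is negative for large $|x|$, both in the interior and on the boundary, and $V\to\infty$.

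\emph{Transience when $\ed>2$.} Let $U=e^{-su}$, so that $U\asymp|x|^{-s}$ uniformly in $s$ and
\[
\Delta U=sU\big(s|\nabla u|^2-(\ed-2)|x|^{-2}\big).
\]
At interior lattice points $|\nabla u|^2\leq Km$. So there are $K_1,K_2>0$, independent of $s$, such that $\D U\leq|x|^{-s}(K_1s^2m-K_2s|x|^{-2})$ for large $|x|$. This also holds on the boundary, where $\mathcal LU=0$ and $|x|^{-2}=o(m)$. The function $V=U-K_1s^2|x|^{-s}\widetilde\Psi$ then satisfies
\[
\D V\leq|x|^{-2-s}(K_0K_1s^2-K_2s).
\]
For small $s$ this is negative, and $V$ is positive and tends to $0$.

\emph{Positive recurrence under~\eqref{eq:P}.} The function $V=w-|x|^{2-s}\widetilde\Psi$ tends to infinity by Proposition~\ref{prop:pos}. By Lemma~\ref{lem:discrete}, $\D V\leq\kappa/4<0$ for large $|x|$.

\emph{No positive recurrence when~\eqref{eq:P} fails.} Now $\Delta W\geq0$. For large $|x|$, the function $U=W-W^{1-s}$ satisfies $\Delta U\geq|x|^{-2s}/K$, and $r_i\cdot\nabla U\geq0$ on $F_i$. By Lemma~\ref{lem:discrete}, $U+|x|^{2-3s}\widetilde\Psi$ has non-negative drift outside a finite set. So for $Q_1$ large,
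\[
V:=\big(U+|x|^{2-3s}\widetilde\Psi-Q_1\big)^+
\]
satisfies $\D V\geq0$ everywhere. By irreducibility there is $x_0$ with $V(x_0)=0$ and $\D V(x_0)>0$. For large $|x|$ we have $V\asymp|x|^2$, and the squared increments of $V$ are at most $K|x|^4m$.

Suppose there is a stationary probability $\varpi$. Then $\sum\varpi\,\D g=0$ for every bounded $g$. Take $g=\omega\widetilde\Psi$ with $\omega=|x|^2/(1+|x|^2/Q)$, and let $Q\to\infty$. Lemma~\ref{lem:discrete}(ii) gives
\[
\sum_{x\neq0}\varpi(x)|x|^2m(x)<\infty .
\]
Next take $g=\phi_Q(V)$. The function $\phi_Q''$ is $O(1/Q)$ and is supported in $[Q,2Q]$. For large $Q$, Taylor's formula thus gives $\D g\geq\phi_Q'(V)\D V-K|x|^2m\,\mathbf 1_{\{|x|^2\geq Q/K\}}$. Summing against $\varpi$, we obtain
\[
\varpi(x_0)\D V(x_0)\leq K\sum_{|x|^2\geq Q/K}\varpi(x)|x|^2m(x).
\]
The left side is positive and the right side tends to $0$ as $Q\to\infty$, a contradiction.
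\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AFM} I.~M. Asymont, G. Fayolle and M.~V. Menshikov. Random walks in a quarter plane with zero drifts: transience and recurrence. \emph{J. Appl. Probab.} 32 (1995).

\bibitem{BDH} M. Bramson, J.~G. Dai and J.~M. Harrison. Positive recurrence of reflecting Brownian motion in three dimensions. \emph{Ann. Appl. Probab.} 20 (2010).

\bibitem{BS} C. Bruggeman and A. Sarantsev. Multiple collisions in systems of competing Brownian particles. \emph{Bernoulli} 24 (2018). arXiv:1309.2621.

\bibitem{BCMR} K. Burdzy, Z.-Q. Chen, D. Marshall and K. Ramanan. Obliquely reflected Brownian motion in nonsmooth planar domains. \emph{Ann. Probab.} 45 (2017).

\bibitem{CMW} C. da Costa, M. Menshikov and A. Wade. Passage-times for partially-homogeneous reflected random walks on the quadrant. arXiv:2307.07458.

\bibitem{EFH} P. Ernst, S. Franceschi and D. Huang. Escape and absorption probabilities for obliquely reflected Brownian motion in a quadrant. \emph{Stochastic Process. Appl.} 142 (2021).

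\bibitem{FMM} G. Fayolle, V.~A. Malyshev and M.~V. Menshikov. \emph{Topics in the Constructive Theory of Countable Markov Chains}. Cambridge University Press, 1995.

\bibitem{FF} J. Flin and S. Franceschi. Reflected Brownian motion in a wedge: sum-of-exponential absorption probability at the vertex and differential properties. arXiv:2403.12661.

\bibitem{Fr} S. Franceschi. How to study reflected Brownian motion in a quadrant via kernel functional equations? A short survey. arXiv:2606.06187.

\bibitem{FR} S. Franceschi and K. Raschel. A dual skew symmetry for transient reflected Brownian motion in an orthant. \emph{Queueing Syst.} 102 (2022). arXiv:2208.00224.

\bibitem{HLS} J.~M. Harrison, H.~J. Landau and L.~A. Shepp. The stationary distribution of reflected Brownian motion in a planar region. \emph{Ann. Probab.} 13 (1985).

\bibitem{IK} T. Ichiba and I. Karatzas. On collisions of Brownian particles. \emph{Ann. Appl. Probab.} 20 (2010).

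\bibitem{IS} T. Ichiba and A. Sarantsev. Yet another condition for absence of collisions for competing Brownian particles. \emph{Electron. Commun. Probab.} 22 (2017).

\bibitem{KW} Y. Kwon and R.~J. Williams. Reflected Brownian motion in a cone with radially homogeneous reflection field. \emph{Trans. Amer. Math. Soc.} 327 (1991).

\bibitem{Ne} Z. Nehari. \emph{Conformal Mapping}. McGraw-Hill, 1952.

\bibitem{RW} M.~I. Reiman and R.~J. Williams. A boundary property of semimartingale reflecting Brownian motions. \emph{Probab. Theory Related Fields} 77 (1988).

\bibitem{Sa} A. Sarantsev. Triple and simultaneous collisions of competing Brownian particles. \emph{Electron. J. Probab.} 20 (2015).

\bibitem{TW} L.~M. Taylor and R.~J. Williams. Existence and uniqueness of semimartingale reflecting Brownian motions in an orthant. \emph{Probab. Theory Related Fields} 96 (1993).

\bibitem{VW} S.~R.~S. Varadhan and R.~J. Williams. Brownian motion in a wedge with oblique reflection. \emph{Comm. Pure Appl. Math.} 38 (1985).

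\end{thebibliography}

\end{document}
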